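# Online contention resolution against an almighty adversary: greedy schemes are universal, and every matroid is 1/3-selectable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every matroid has a $1/3$-selectable greedy online contention resolution scheme (OCRS), and that selectability $1/3-\varepsilon$ is achievable in polynomial time. The previous guarantee against an almighty adversary was the $1/4$ of Feldman, Svensson and Zenklusen (2016). We also prove that, for every downward-closed constraint, arbitrary online algorithms are no more powerful than greedy ones against this adversary. It follows that no scheme beats $1/e$ for matroids, that the optimal constant for matchings is exactly $1/(2e)$, and that the optimal constant for matchings in rank-$d$ hypergraphs is exactly $1/(ed)$.

## 1. Introduction

Let $\mathcal F\subseteq 2^E$ be a nonempty downward-closed family, let $n=|E|$, and let $x$ lie in the convex hull of the indicator vectors of $\mathcal F$. A random *active set* $A$ contains each element $i$ independently with probability $x_i$. We ignore elements with $x_i=0$.

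An *OCRS* knows $\mathcal F$ and $x$. The elements arrive one at a time and reveal whether they are active. The OCRS irrevocably accepts or rejects each active element, keeping the accepted set in $\mathcal F$.

An *almighty adversary* chooses the arrival order knowing $A$ and all the coins of the scheme. The scheme is *$c$-selectable against the almighty adversary* if $\Pr[i\text{ is accepted}\mid i\in A]\ge c$ for every $i$ and every such adversary. Since an adversary can target $i$, this is equivalent to
$$\Pr[\,i\text{ is accepted in every arrival order}\mid i\in A\,]\ge c\qquad\text{for all } i.$$

A *greedy* OCRS draws a downward-closed family $\mathcal G\subseteq\mathcal F$ in advance. It accepts an active element whenever the accepted set stays in $\mathcal G$. Call $i$ *free* if $I\cup\{i\}\in\mathcal G$ for every $I\in\mathcal G$ with $I\subseteq A$. This event does not depend on whether $i$ is active. Following [FSZ], a greedy OCRS is *$c$-selectable* if every element is free with probability at least $c$. A free active element is accepted in every order.

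### Previous results

Feldman, Svensson and Zenklusen [FSZ] introduced these notions. They gave greedy schemes with selectability $1/4$ for matroids, $1/(2e)$ for matchings, and at least $1/(e(d+1))$ for intersections of $d$ matroids.

To our knowledge, $1/4$ has remained the best guarantee for general matroids against the almighty adversary. Later improvements restrict the matroid or relax the requirement.

- **Special matroids.** Livanos [Liv] obtained $1/e$ for partition and transversal matroids, and proved that no *greedy* scheme beats $1/e$ in rank one. Dinev and Weinberg [DW] proved that the optimum for $k$-uniform matroids is $1-\Theta(\sqrt{\log k/k})$. Alon et al. [AGP+] achieved this rate for $k$-fold matroid unions.
- **A weaker adversary.** Lee and Singla [LS] obtained $1/2$ for all matroids when the order is fixed and known.
- **Total value only.** Abdi, Banihashem, Hajiaghayi and Mittal [ABHM] recently proved a $1/2$ matroid prophet inequality against the almighty adversary. As they point out, it gives no per-element guarantee.

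### New results

**Theorem 1.** *For every matroid $M$ and every $x$ in its matroid polytope, there is a $1/3$-selectable greedy OCRS. For every $\varepsilon>0$, a $(1/3-\varepsilon)$-selectable greedy OCRS can be constructed and run with $\mathrm{poly}(n,1/\varepsilon)$ independence queries and arithmetic operations.*

**Theorem 2.** *For every downward-closed $\mathcal F$, every $x$ and every $c$, some OCRS is $c$-selectable against the almighty adversary if and only if some greedy OCRS is $c$-selectable.*

**Theorem 3.** *For every $d\ge1$, the optimal selectability against the almighty adversary, over all OCRSs, for matchings in hypergraphs with edges of size at most $d$ is exactly $1/(ed)$. The upper bound holds already for intersections of $d$ partition matroids.*

The new part of Theorem 3 is the upper bound. It shows that the matching scheme of [FSZ] is optimal, and that the optimum for intersections of $d$ matroids is $(1+o(1))/(ed)$ as $d\to\infty$. For a single matroid, the optimum now lies between $1/3$ and $1/e\approx0.368$. We do not determine it exactly.

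### Where 1/3 comes from

This subsection is motivation only. Sample each element $i$ at Poisson rate $tx_i$, and suppose all elements have the same probability $q(t)$ of not being spanned by the sample. For $t\le 1$, subsampling and running the greedy algorithm has selectability at least $tq(t)$. Let $c$ be the largest of these values.

The area under $q$ is $r(E)/x(E)\ge1$, where $r$ is the rank function. Let $q(t_0)=1/e$. We may assume $t_0\le 1$, since otherwise $c\ge 1/e$. Split the area into three parts.

1. The part above height $1/e$ is at most $\int_{1/e}^1 (c/\lambda)\,d\lambda=c$.
2. The rectangle below it has area $t_0/e\le c$.
3. An inequality from reliability theory gives $q(t)\le e^{-t/t_0}$ for $t\ge t_0$. So the tail has area at most $t_0/e\le c$.

Hence $c\ge1/3$. In general, elements are spanned at very different times and some must be protected from others. Lemma 7 extends the three-part bound to this setting.

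We prove Theorem 1 in Sections 2–5, and Theorems 2 and 3 in Section 6.

## 2. Plans and a weighted reduction

Write $\mathrm{cl}$ for matroid closure and $u(X)=\sum_{i\in X}u_i$. The matroid polytope is
$$P(M)=\{u\ge0: u(X)\le r(X)\text{ for all }X\subseteq E\}.$$
A set $X$ is *tight* for $u\in P(M)$ if $u(X)=r(X)$. In that case the restriction of $u$ to $E\setminus X$ lies in $P(M/X)$.

We use summation by parts in the following form. If $\alpha(U)\le\beta(U)$ for every prefix $U$ of an ordered set, and $\ell$ is nonnegative and nonincreasing, then $\sum\ell_i\alpha_i\le\sum\ell_i\beta_i$.

For $y\in\mathbb R_{\ge0}^E$, let $R_y$ contain each $i$ independently with probability $1-e^{-y_i}$. For $X\subseteq E$ define
$$f^X(y)=\mathbb E\,r(X\cup R_y),\qquad q_i^X(y)=\Pr[i\notin \mathrm{cl}(X\cup R_y)].$$
We omit the superscript when $X=\varnothing$. The probability $q_i^X(y)$ is nonincreasing in $X$ and in $y$. Conditioning on $R_y\setminus\{i\}$ gives
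$$\frac{\partial f^X}{\partial y_i}=e^{-y_i}\Pr\bigl[i\notin\mathrm{cl}(X\cup (R_y\setminus\{i\}))\bigr]=q_i^X(y).\tag{1}$$

### Plans

A *plan* for $(M,x)$ consists of a chain $\varnothing=F_0\subset\dots\subset F_m=E$ and a vector $0\le y\le x$. The chain defines the matroid
$$N=\bigoplus_k (M|F_k)/F_{k-1},$$
whose independent sets are independent in $M$. The *score* of element $i$ is
$$g_i=y_i\Pr[i\notin\mathrm{cl}_N(R_y)].$$

A plan defines a greedy OCRS. Retain each $i$ independently with probability $(1-e^{-y_i})/x_i\le1$, and let $\mathcal G$ consist of the $N$-independent sets of retained elements. The set of active retained elements is distributed as $R_y$. Therefore
$$\Pr[i\text{ is free}]=\frac{1-e^{-y_i}}{x_i}\Pr[i\notin\mathrm{cl}_N(R_y\setminus\{i\})]=\frac{e^{y_i}-1}{x_i}\Pr[i\notin\mathrm{cl}_N(R_y)]\ge\frac{g_i}{x_i}.\tag{2}$$

For weights $w\ge0$, let $V(M,x,w)$ be the maximum of $\sum_iw_ig_i$ over all plans. Concatenating chains gives
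$$V(M,x,w)\ge V(M|X,x,w)+V(M/X,x,w).\tag{3}$$
Using a single block in $M/X$ gives, for $0\le y\le x$,
$$V(M/X,x,w)\ge \mathrm{val}^X(y):=\sum_{i\notin X}w_iy_iq_i^X(y).\tag{4}$$

The main work is the following proposition, proved in Section 4.

**Proposition 4.** *Let $x_i>0$ and $w_i\ge1$ for all $i$, and put $v_i=w_ix_i$. If $v\in P(M)$, then*
$$V(M,x,w)\ge\frac{2v(E)-x(E)}3 .$$

### Proposition 4 implies the first claim of Theorem 1

Let $x\in P(M)$ and $w>0$. We first show that
$$V(M,x,w)\ge\tfrac13\sum_iw_ix_i.\tag{5}$$
We split $M$ into minors using a descending price. Related decompositions appear in [ABHM, KP].

Start with $x'=0$ and a price $T>\max_iw_i$. Lower $T$ continuously. Whenever $T$ reaches the weight of some remaining elements, pause, and raise their coordinates $x_i'$ continuously from $0$ to $x_i$, one at a time. The vector $v_i=w_ix_i'/T$ is continuous and nondecreasing during this process.

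Whenever a nonempty set becomes tight for $v$ in the current matroid, make a maximal tight set the next block $B_k$. Record the current price $T_k$, freeze $x'$ on $B_k$, and contract $B_k$. The remaining vector stays in the polytope of the current matroid. Every element enters a block at a positive price, since otherwise its coordinate $v_i$ would tend to infinity.

Let $M_k$ be the minor on $B_k$, and let $r_k$ be its rank. On $B_k$ we have $x'_i=x_i$ if $w_i>T_k$, and $x_i'=0$ if $w_i<T_k$. Tightness gives $\sum_{i\in B_k}w_ix_i'=T_kr_k$.

Apply Proposition 4 to $(M_k,x',w/T_k)$ with the elements having $x_i'=0$ deleted. These elements can be put back into the last block of the resulting plan, with $y_i=0$, without changing any score. By (3),
$$3V(M,x,w)\ge\sum_kT_k\bigl(2r_k-x'(B_k)\bigr).\tag{6}$$
On the other hand, $(w_i-T_k)x_i\le(w_i-T_k)x_i'$ on $B_k$, so
$$\sum_{i\in B_k}w_ix_i\le T_k\bigl(x(B_k)+r_k-x'(B_k)\bigr).\tag{7}$$
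The prices are nonincreasing, and $x(B_1\cup\dots\cup B_k)\le r_1+\dots+r_k$ for every $k$. Summation by parts gives $\sum_kT_kx(B_k)\le\sum_kT_kr_k$. Together with (6) and (7), this proves (5).

We finish by duality, as in [CVZ]. The convex hull of the score vectors of all plans is compact. If none of its points dominated $x/3$, a separating hyperplane would give weights $w\ge0$ violating (5). A small perturbation would make these weights positive, a contradiction. So some distribution over plans has $\mathbb E g_i\ge x_i/3$ for all $i$. By (2), it defines a $1/3$-selectable greedy OCRS. ∎

## 3. Two lemmas

Let $\kappa(a)=a\ln(1/a)$ on $[0,1]$, with $\kappa(0)=0$. The first lemma is due to Birnbaum, Esary and Marshall [BEM]. We include its short proof.

**Lemma 5.** *Let $\mathcal D\subseteq2^E$ be downward-closed and let $a(s)=\Pr[R_{sy}\in\mathcal D]$. Then $-a'(1)\ge\kappa(a(1))$.*

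*Proof.* We use induction on $|E|$. The case $E=\varnothing$ is trivial.

Fix $j\in E$ and evaluate all quantities at $s=1$. Let $u=e^{-y_j}$. Let $a_0\ge a_1$ be the probabilities of the event conditioned on $j$ being absent and present, respectively. Then $a=a_1+u(a_0-a_1)$. The product rule and the induction hypothesis give
$$-a'\ge\kappa(u)(a_0-a_1)+u\kappa(a_0)+(1-u)\kappa(a_1)=\kappa(ua_0)-\kappa(ua_1)+\kappa(a_1).$$
The intervals $[ua_1,ua_0]$ and $[a_1,a]$ have equal length, and $ua_1\le a_1$. Since $\kappa$ is concave, $\kappa(ua_0)-\kappa(ua_1)\ge\kappa(a)-\kappa(a_1)$. ∎

The second lemma converts expected rank into weighted score. Its proof repeatedly thins the elements that are too likely to be spanned.

**Lemma 6.** *Suppose $w_i\ge1$ and $0\le w_iy_i\le1$ for all $i$. Suppose also that, for each $i$, either $p_i=e^{-w_i}$ or $e^{-w_i}\le p_i\le q_i(y)$. Then some $0\le z\le y$ satisfies*
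$$\mathrm{val}(z)\ge f(y)+\sum_iy_ip_i\,(w_i-1+\ln p_i).\tag{8}$$

*Proof.* For $s\in[0,1]$ define
$$\theta_i(s)=\max\{e^{-w_is},p_i\},\qquad \Phi_s(z)=f(z)-\sum_i\theta_i(s)z_i .$$
Let $s_i=\ln(1/p_i)/w_i\in[0,1]$ be the point from which $\theta_i$ is constant.

Fix a positive integer $m$ and start from $z=y$. For $k=m,m-1,\dots,1$, run the following round:

> While some $i$ has $z_i>0$ and $q_i(z)<\theta_i(k/m)$, decrease $z_i$ by $y_i/m$.

Let $z^k$ be the vector at the end of round $k$. Put $z(s)=z^k$ for $s\in((k-1)/m,k/m]$.

The stopping rule gives $\mathrm{val}(z^k)\ge\sum_iw_iz_i^k\theta_i(k/m)$. Each $\theta_i$ is monotone with values in $[0,1]$, and $w_iz_i^k\le1$. Hence
$$\frac1m\sum_k\mathrm{val}(z^k)\ge\int_0^1\sum_iw_i\theta_i(s)z_i(s)\,ds-\frac nm.\tag{9}$$

If $k/m>s_i$, then $p_i>e^{-w_i}$, so $\theta_i(k/m)=p_i\le q_i(y)\le q_i(z)$. Element $i$ is not decreased in such a round. Thus $z_i(s)=y_i$ for $s>s_i$. Moreover, for $s\neq s_i$,
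$$w_i\theta_i(s)=-\theta_i'(s)+w_ip_i\mathbf 1[s>s_i].$$
So the integral in (9) equals
$$\sum_k\bigl[\Phi_{k/m}(z^k)-\Phi_{(k-1)/m}(z^k)\bigr]+\sum_iy_ip_i(w_i+\ln p_i).\tag{10}$$

By (1), $\partial q_i/\partial z_i=-q_i$, so $q_i$ rises by at most $1/m$ during one decrement of $z_i$. A decrement in round $k$ therefore lowers $\Phi_{k/m}$ by at most $1/m^2$. There are at most $nm$ decrements in total. By telescoping, the first sum in (10) is at least
$$\Phi_1(y)-\Phi_0(z^1)-n/m.$$

Finally, $\Phi_1(y)=f(y)-\sum_i p_iy_i$ and $\Phi_0(z^1)=f(z^1)-z^1(E)\le0$. So some $z^k$ satisfies (8) up to an additive error of $2n/m$. Let $m\to\infty$ and use compactness. ∎

## 4. Three candidates for the last block

Assume the hypotheses of Proposition 4, and put
$$\gamma_i=\frac{2v_i-x_i}{3}=x_i\,\frac{2w_i-1}3 .$$
We look for a proper subset $X$ to protect, such that the last block $M/X$ earns its share $\gamma(E\setminus X)$. The next lemma shows that one of three candidates works.

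**Lemma 7.** *Suppose in addition that $v(E)=r(E)$. Then there are vectors $0\le z\le y\le x$ and sets $S\subseteq K\subseteq E$ with*
$$\mathrm{val}(z)+\mathrm{val}^S(y)+\tfrac43\,\mathrm{val}^K(y)\ \ge\ \gamma(E)+\gamma(E\setminus S)+\tfrac43\,\gamma(E\setminus K).\tag{11}$$

*Proof.* **Step 1: the candidates.** Put
$$t_i=\min\{1,\;ew_i/3\},\qquad y_i=t_ix_i.$$
All quantities $f^X$ and $q_i^X$ below are evaluated at $y$.

Let $S$ minimize $f^X-v(X)/3$ over all $X\subseteq E$. Then
$$f^S\le f+v(S)/3,\qquad f^{S\cup U}-f^S\ge v(U)/3\quad\text{for all }U\subseteq E\setminus S.\tag{12}$$

To define $K$, we use the closure procedure of [FSZ], started from $S$. Set $K=S$. While some $i\notin K$ has $q_i^K\le1/e$, add it to $K$. At the end, $q_i^K>1/e$ for all $i\notin K$. We allow $S$ or $K$ to equal $E$.

Apply Lemma 6 with $p_i=e^{-w_i}$ for $i\in K$ and $p_i=q_i^K$ for $i\notin K$. Its hypotheses hold because $w_iy_i\le v_i\le1$, and because $e^{-w_i}\le 1/e<q_i^K\le q_i$ outside $K$. We obtain $z$ with
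$$\mathrm{val}(z)\ge f-\sum_{i\in K}y_ie^{-w_i}+\sum_{i\notin K}y_iq_i^K\bigl(w_i-1+\ln q_i^K\bigr).\tag{13}$$

**Step 2: a lower bound on the expected rank.** Let $h(a)=a-\kappa(a)=a(1+\ln a)$. This function is nonpositive on $[0,1/e]$, and it is nonnegative and increasing on $[1/e,1]$. For $i\in K\setminus S$, let $\ell_i$ be $\ln(1/q_i^S)-1$ truncated to the interval $[0,1]$. We claim that
$$f\ \ge\ v(E)-\frac{v(S)}3-\sum_{i\notin S}y_iq_i^S+\frac13\sum_{i\in K\setminus S}v_i\ell_i-\sum_{i\notin K}v_i\,h(q_i^K).\tag{14}$$

Order $E\setminus S$ in three consecutive groups:

1. the elements with $q_i^S<1/e$, all of which lie in $K$, by nondecreasing $q_i^S$;
2. the other elements of $K\setminus S$, in the order in which they were added;
3. the elements outside $K$, by nondecreasing $q_i^K$.

Let $X_i$ consist of $S$ and the predecessors of $i$, and put $a_i=q_i^{X_i}$. Then $a_i=f^{X_i\cup\{i\}}-f^{X_i}$. Hence $a(U)=f^{S\cup U}-f^S$ for every prefix $U$, and in particular
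$$\sum_{i\notin S} a_i=r(E)-f^S.$$

With the order fixed, this identity also holds with $sy$ in place of $y$. Differentiate it at $s=1$ using (1), and apply Lemma 5 to each $a_i$. This gives $\sum_{i\notin S}\kappa(a_i)\le\sum_{i\notin S}y_iq_i^S$. Therefore
$$r(E)-f^S\le\sum_{i\notin S}y_iq_i^S+\sum_{i\notin S}h(a_i).\tag{15}$$

We bound the last sum in two parts. In the first group, $a_i\le q_i^S$. In the second, $a_i\le1/e$ and $\ell_i=0$. In both cases $h(a_i)\le-a_i\ell_i$. The $\ell_i$ are nonincreasing along $K\setminus S$, and (12) gives $a(U)\ge v(U)/3$ for every prefix $U$. Summation by parts yields
$$\sum_{i\in K\setminus S}h(a_i)\le-\frac13\sum_{i\in K\setminus S}v_i\ell_i.\tag{16}$$

Let $B$ be the set of elements $i$ of the third group with $i\notin\mathrm{cl}(X_i)$. The other elements of this group have $a_i=0$. For $i\in B$ we have $a_i\le q_i^K$ and $q_i^K>1/e$, so $h(a_i)\le h(q_i^K)$. Every suffix $U$ of the third group satisfies
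$$|B\cap U|=r(E)-r(E\setminus U)\le v(E)-v(E\setminus U)=v(U).$$
The values $h(q_i^K)$ are nonnegative and nondecreasing along this group. Summation by parts in the reverse order yields
$$\sum_{i\notin K}h(a_i)\le\sum_{i\in B}h(q_i^K)\le\sum_{i\notin K}v_i\,h(q_i^K).\tag{17}$$

Now (15)–(17), the first inequality in (12), and $r(E)=v(E)$ give (14).

**Step 3: comparison element by element.** Substitute (14) into (13), and add $\mathrm{val}^S(y)+\frac43\mathrm{val}^K(y)$. This bounds the left side of (11) from below by $\sum_ix_iC_i$. Dropping the index $i$,
$$
C=\begin{cases}
\frac23w-te^{-w}, & i\in S,\\[3pt]
w-te^{-w}+(w-1)tq^S+\frac13w\ell, & i\in K\setminus S,\\[3pt]
w+(w-1)tq^S+tq^K\bigl(\frac73w-1+\ln q^K\bigr)-w\,h(q^K), & i\notin K.
\end{cases}
$$
It suffices to show that $C$ is at least $1$, $2$ and $10/3$ times $(2w-1)/3$ in the three cases, respectively. We use
$$t\ge e/3>9/10,\qquad te^{-w}\le we^{1-w}/3\le1/3.$$

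*Case $i\in S$.* Here $C\ge(2w-1)/3$ is immediate.

*Case $i\in K\setminus S$.* We have $eq^S+\ell\ge1$. This is clear if $\ell\in\{0,1\}$, and otherwise $eq^S=e^{-\ell}\ge1-\ell$. Therefore
$$C\ge w-\frac13+\frac{w-1}3\,(eq^S+\ell)\ge 2\cdot\frac{2w-1}3 .$$

*Case $i\notin K$.* Since $q^S\ge q^K$, we have $C\ge H(q^K)$, where
$$H(q)=w+tq\Bigl(\frac{10}3w-2+\ln q\Bigr)-wq(1+\ln q).$$
For $q\in[1/e,1]$, put $L=\ln(1/q)\in[0,1]$. Then
$$H'(q)=t\Bigl(\frac{10}3w-1-L\Bigr)-w(2-L)\ge\Bigl(w-\frac9{10}\Bigr)(1+L)>0 .$$
Thus
$$C\ge H(1/e)=w+\frac te\Bigl(\frac{10}3w-3\Bigr).$$
For $w\le3/e$ we have $t/e=w/3$, so the right side equals $\frac{10}9w^2\ge\frac{10}9(2w-1)$.

For $w\ge3/e$ we have $t=1$, and the right side is affine in $w$ with slope $1+\frac{10}{3e}$. This slope exceeds $\frac{20}9$ because $e<\frac{30}{11}$. So the bound $C\ge\frac{10}9(2w-1)$ holds for all $w\ge1$. ∎

**Proof of Proposition 4.** We use induction on $|E|$. The empty case is trivial.

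Let $\lambda\ge1$ be the largest number with $\lambda v\in P(M)$. The proposition for the weights $\lambda w$ gives $V(M,x,w)\ge(2v(E)-x(E)/\lambda)/3$, which implies the proposition for $w$. So we may assume that some nonempty set $F$ is tight for $v$.

If $F\ne E$, apply the induction hypothesis to $M|F$ and $M/F$, and use (3).

If $F=E$, Lemma 7 gives
$$\bigl[\mathrm{val}(z)-\gamma(E)\bigr]+\bigl[\mathrm{val}^S(y)-\gamma(E\setminus S)\bigr]+\tfrac43\bigl[\mathrm{val}^K(y)-\gamma(E\setminus K)\bigr]\ge0 .$$
The second bracket vanishes if $S=E$, and the third vanishes if $K=E$. So one of the pairs $(X,u)=(\varnothing,z),(S,y),(K,y)$ has $X\ne E$ and $\mathrm{val}^X(u)\ge\gamma(E\setminus X)$. By induction, $V(M|X,x,w)\ge\gamma(X)$. Now (3) and (4) give $V(M,x,w)\ge\gamma(E)$. ∎

## 5. Polynomial time

We now prove the second claim of Theorem 1. Fix an accuracy $\delta>0$. Every probability below is estimated to within $\delta$ from fresh samples. By shifting an estimate, we can make its error one-sided. By Hoeffding's inequality, polynomially many samples make all estimates valid with probability at least $1-\varepsilon$.

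**Implementing Lemma 7.**

- *The set $S$.* Replace $f^X(y)$ by its average over a common list of samples of $R_y$. By a union bound over the $2^n$ sets $X$, polynomially many samples give error at most $\delta/2$ for all $X$. The empirical objective is submodular, so it can be minimized in polynomial time [Sch]. Both inequalities in (12) then hold up to $\delta$. Since $\ell_i\le 1$, this costs at most $2\delta$ in (14).
- *The set $K$.* Run the closure procedure with underestimates of $q_i^K$, and use the final underestimates as $p_i$ for $i\notin K$. We still have $1/e<p_i\le q_i^K$ outside $K$. In the second group we now have $a_i\le1/e+\delta$, so $h(a_i)\le2\delta$. Using $p_i$ in place of $q_i^K$ changes each term of (13) by at most $\delta$.
- *The vector $z$.* Run the procedure of Lemma 6 with $m=\lceil1/\delta\rceil$ and overestimates of $q_i(z)$. Every decrement still has $q_i(z)<\theta_i(k/m)$. The stopping rule holds up to $\delta$, which costs at most $n\delta$ in (9).

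Thus (11) holds up to $O(n\delta)$ for some $z=z^k$. Among the candidates $(X,u)=(\varnothing,z^k),(S,y),(K,y)$ with $X\neq E$, choose the one with the largest estimate of $\mathrm{val}^X(u)-\gamma(E\setminus X)$. Its true value is at least $-O(n\delta)$.

**Finding a plan for given weights.** The descending-price process and the proof of Proposition 4 use $O(n)$ line searches in matroid polytopes. These reduce to submodular minimization [Sch].

Lemma 7 is used at most $n$ times, because each use fixes a nonempty block of the final plan. In the original units, each error is multiplied by at most $\max_kT_k\le\sum_i w_ix_i$. Taking $\delta=\Theta(\varepsilon/n^2)$, we obtain a plan with
$$\sum_iw_ig_i\ge(1/3-\varepsilon)\sum_iw_ix_i.$$

**Mixing plans.** Given a positive probability vector $\pi$ on $E$, use the weights $w_i=\pi_i/x_i$. The resulting plan has $\sum_i\pi_i\,g_i/x_i\ge1/3-\varepsilon$. The payoffs $g_i/x_i$ lie in $[0,1]$ and can be estimated by sampling.

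The multiplicative-weights method for zero-sum games [AHK] therefore produces $O(\varepsilon^{-2}\log (2n))$ plans whose uniform mixture has $\mathbb E g_i/x_i\ge1/3-O(\varepsilon)$ for every $i$. The preprocessing is independent of the active set, so a failed estimate costs at most a further $\varepsilon$ in selectability. Rescaling $\varepsilon$ and applying (2) completes the proof of Theorem 1. ∎

## 6. Greedy schemes are universal

### Proof of Theorem 2

A $c$-selectable greedy OCRS is $c$-selectable against the almighty adversary, since free active elements are accepted in every order.

For the converse, fix the coins of an arbitrary OCRS, making it deterministic. For $i\in Z\subseteq E$, call $i$ *safe in $Z$* if there is an active set $A\supseteq Z$ on which the algorithm accepts $i$ in every order.

Suppose $i$ is safe in $Z$ and the first $|Z|$ arrivals are the elements of $Z$, all active. Then the algorithm accepts $i$, because this history is the beginning of a run on $A$.

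Define
$$\mathcal G=\{I\subseteq E:\text{ every nonempty }Z\subseteq I\text{ contains an element that is safe in }Z\}.$$
This family contains $\varnothing$ and is downward-closed. We check two properties.

*First, $\mathcal G\subseteq\mathcal F$.* Let $I\in\mathcal G$. By repeatedly removing a safe element, we can order $I$ as $i_1,\dots,i_m$ so that each $i_k$ is safe in $\{i_1,\dots,i_k\}$. If these elements arrive first, in this order and all active, the algorithm accepts all of them. Hence $I\in\mathcal F$.

*Second, if the algorithm accepts $i$ in every order on an active set $A$, then $i$ is free for $\mathcal G$ and $A$.* Let $I\in\mathcal G$ with $I\subseteq A$, and let $Z\subseteq I\cup\{i\}$ be nonempty. If $i\in Z$, then $i$ is safe in $Z$, as witnessed by $A$. Otherwise $Z\subseteq I$, so $Z$ contains a safe element. Hence $I\cup\{i\}\in\mathcal G$.

Now draw the coins of the original scheme and run the greedy scheme of the resulting family $\mathcal G$. For every $i$,
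$$\Pr[i\text{ is free}]=\Pr[i\text{ is free}\mid i\in A]\ge\Pr[i\text{ is accepted in every order}\mid i\in A]\ge c.\qquad∎$$

Theorem 2 concerns existence. We do not claim that this conversion is efficient.

### Proof of Theorem 3

*Achievability.* This is the argument of [FSZ] for $d=2$. Put $y=x/d$, retain each edge $i$ with probability $(1-e^{-y_i})/x_i$, and let $\mathcal G$ consist of the matchings of retained edges. A retained edge is free if no other active retained edge meets it. The edges meeting $i$, including $i$ itself, have total $y$-mass at most $1$. Thus
$$\Pr[i\text{ is free}]\ge\frac{e^{y_i}-1}{x_i}\,e^{-1}\ge\frac1{ed}.$$

*Upper bound.* For $d\ge2$, take the complete $d$-partite $d$-uniform hypergraph with $m$ vertices in each part, and let $x_i=m^{1-d}$. For $d=1$, take $m$ vertices with $m$ singleton edges at each, and let $x_i=1/m$.

In both cases the matchings form an intersection of $d$ partition matroids, and $x$ is the average of the perfect matchings. Also, $x(E)=m$, each edge has mass at most $1/m$, and the edges through any two distinct vertices have total mass at most $1/m$.

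By Theorem 2 it suffices to consider greedy schemes. Fix $\mathcal G$, and let $J=\{i:\{i\}\in\mathcal G\}$. Let $D_u$ be the $x$-mass of the edges of $J$ at vertex $u$.

An edge $i$ can be free only if $i\in J$ and no other edge of $J$ that meets $i$ is active. By inclusion–exclusion, those other edges have mass at least $\sum_{u\in i}D_u-d^2/m$. The AM–GM inequality gives
$$\Pr[i\text{ is free}]\le e^{d^2/m}\,e^{-\sum_{u\in i}D_u}\le\frac{e^{d^2/m}}d\sum_{u\in i}e^{-dD_u}.$$
There are $dm$ vertices, and $De^{-dD}\le1/(ed)$ for all $D\geq 0$. Therefore
$$\sum_ix_i\Pr[i\text{ is free}]\le\frac{e^{d^2/m}}d\sum_uD_ue^{-dD_u}\le e^{d^2/m}\,\frac m{ed}.$$
Averaging over $\mathcal G$, a $c$-selectable scheme must satisfy $cm\le e^{d^2/m}m/(ed)$. Letting $m\to\infty$ gives $c\le1/(ed)$. ∎
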